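\documentclass[11pt,reqno]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\bS}{\mathbf S}
\newcommand{\D}{\mathscr D}
\newcommand{\A}{\mathscr A}
\newcommand{\FF}{\mathcal F}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Long range quantum Heisenberg ferromagnets]{Spontaneous magnetization for long range quantum Heisenberg ferromagnets in random environments}
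\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isotropic quantum Heisenberg ferromagnet on $\Z^d$, of any spin, is spontaneously magnetized at low positive temperature when its couplings are on average comparable to $|x-y|^{-(d+\alpha)}$ with $\alpha\in(0,d)$. This range is optimal for $d=1,2$. For $d=1$ and regularly varying couplings $\varphi(|x-y|)$, order occurs if and only if $\sum_n (n^3\varphi(n))^{-1}<\infty$. The couplings may be deterministic, or independent with different laws, and they may vanish with positive probability. At each scale we replace the many bonds between two adjacent blocks by their mean, and we align the two blocks by a diamagnetic inequality. Reflection positivity is not used.
\end{abstract}

\maketitle

\section{Introduction and main result}

Fix $d\ge1$ and $S\in\{\frac12,1,\frac32,\dots\}$. For a finite set $\Lambda\subset\Z^d$, let $\bS_x=(S^1_x,S^2_x,S^3_x)$, $x\in\Lambda$, be the spin-$S$ operators on $\bigotimes_{x\in\Lambda}\mathbb C^{2S+1}$. For $A\subset\Lambda$ put $\bS_A:=\sum_{x\in A}\bS_x$. The \emph{total spin} of $A$ is the operator $T_A\ge0$ with $T_A(T_A+1)=\bS_A\cdot\bS_A$. It satisfies $T_A\le S|A|$. The quantum Heisenberg ferromagnet has the Hamiltonian
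\begin{equation}\label{e:H}
H_\Lambda:=\sum_{\{x,y\}\subset\Lambda}J_{xy}h_{xy},\qquad h_{xy}:=S^2-\bS_x\cdot\bS_y,
\end{equation}
where the sum runs over unordered pairs of distinct sites, called bonds, and $J_{xy}\ge0$. Note that $0\le h_{xy}\le S(2S+1)$. We write $\langle\cdot\rangle_{\Lambda,\beta,\lambda}$ for the Gibbs state of $H_\Lambda-\lambda S^3_\Lambda$ at inverse temperature $\beta$, and omit $\lambda$ when it is zero. With $\Lambda_n:=\{0,\dots,2^n-1\}^d$, the spontaneous magnetization is
$$
m_*(\beta):=\liminf_{\lambda\downarrow0}\liminf_{n\to\infty}|\Lambda_n|^{-1}\langle S^3_{\Lambda_n}\rangle_{\Lambda_n,\beta,\lambda}.
$$
We define $m^*(\beta)$ in the same way with two upper limits. Our couplings have the form
$$
J_{xy}=\kappa(x,y)\,\varphi(|x-y|),
$$
where $\varphi$ is deterministic and $\kappa(x,y)=\kappa(y,x)$ are random variables under a probability measure $\Pp$ with expectation $\Ee$. The basic example is $\kappa\equiv1$ and $\varphi(r)=r^{-(d+\alpha)}$.

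In this example the argument of Mermin and Wagner \cite{MW} excludes magnetization when $d\le2$ and $\alpha\ge d$; see \cite{BPK,Br}. For classical spins, order in the complementary range is well understood. Dyson \cite{Dy} treated the Ising chain by comparison with a hierarchical model, and Kunz and Pfister \cite{KP} treated the plane rotator. The infrared bounds of Fr\"ohlich, Simon and Spencer \cite{FSS} were extended to reflection positive long range interactions by Fr\"ohlich, Israel, Lieb and Simon \cite{FILS}, which covers the classical Heisenberg model. Dyson, Lieb and Simon \cite{DLS} developed that method for quantum antiferromagnets and the quantum XY model.

Neither approach applies to \eqref{e:H}. Correlations are not monotone in the couplings \cite{HS}, and reflection positivity fails \cite{Sp}. Proving order in the quantum ferromagnet thus became a classical problem; see Lieb \cite{Li} for its nearest neighbor form. The model on the complete graph was solved by T\'oth \cite{T1} and Penrose \cite{Pe}. On $\Z^3$, Correggi, Giuliani and Seiringer \cite{CGS} found the low temperature free energy, and order up to distances that grow with $\beta$. The methods of Ba{\l}aban \cite{Ba} and of Garban and Spencer \cite{GS} avoid reflection positivity, but concern classical spins.

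\medskip

We solve the problem for long range interactions under the following assumptions.

\medskip

\noindent{\bf Assumption (A0)} {\it The function $\varphi:[1,\infty)\to(0,\infty)$ is non-increasing, and $\int_1^\infty r^{d-1}\varphi(r)\,dr<\infty$. The variables $\kappa(x,y)$, indexed by bonds, are independent and non-negative, and $\sup_{x,y}\Ee[\kappa(x,y)^2]<\infty$. There are $\kappa_0,r_0>0$ such that $\Ee[\kappa(x,y)]\ge\kappa_0$ whenever $|x-y|\ge r_0$.}

\medskip

\noindent{\bf Assumption (A1)} \ $\displaystyle\int_1^\infty\frac{dr}{r^{2d+1}\varphi(r)}<\infty$.

\medskip

\begin{theorem}\label{t:main}
Assume {\bf(A0)} and {\bf(A1)}. For every $\e\in(0,1)$ there is a non-random $\beta_0<\infty$ such that, almost surely, for all $\beta\ge\beta_0$,
\begin{equation}\label{e:main}
\liminf_{n\to\infty}|\Lambda_n|^{-1}\langle T_{\Lambda_n}\rangle_{\Lambda_n,\beta}\ge(1-\e)S.
\end{equation}
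Consequently, for these $\beta$,
\begin{equation}\label{e:main2}
\liminf_{n\to\infty}\frac1{|\Lambda_n|^{2}}\sum_{x,y\in\Lambda_n}\langle\bS_x\cdot\bS_y\rangle_{\Lambda_n,\beta}\ge(1-\e)^2S^2
\quad\text{and}\quad m_*(\beta)\ge(1-\e)S.
\end{equation}
\end{theorem}

The next statement is known for $\kappa\equiv1$; see \cite{BPK}. We include its short extension to random couplings in order to show sharpness.

\begin{proposition}\label{p:MW}
Assume {\bf(A0)}. If the random walk on $\Z^d$ with jump rates $\varphi(|x-y|)$ is recurrent, then almost surely $m^*(\beta)=0$ for all $\beta<\infty$.
\end{proposition}

\begin{corollary}\label{c:sharp}
Assume {\bf(A0)}.
\begin{itemize}
\item[(i)] Let $d\in\{1,2\}$ and $\varphi(r)=r^{-(d+\alpha)}$ with $\alpha>0$. Then almost surely $m_*(\beta)>0$ for all large $\beta$ if and only if $\alpha<d$.
\item[(ii)] Let $d=1$ and let $\varphi$ be regularly varying at infinity. Then almost surely $m_*(\beta)>0$ for all large $\beta$ if and only if $\sum_{n\ge1}(n^3\varphi(n))^{-1}<\infty$.
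\end{itemize}
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] To our knowledge, Theorem \ref{t:main} is new already for $\kappa\equiv1$, $S=1/2$ and pure power laws. It cannot be obtained by comparison with a finite range model, since monotonicity in $J$ is not available and finite range models do not order for $d\le2$. The series in Corollary \ref{c:sharp}(ii) goes back to Dyson \cite{Dy}, whose condition for the Ising chain has an extra factor $\log\log n$; see also \cite{FILS}.

\item[(ii)] Our treatment of the randomness in the couplings uses an idea of X.~Chen, Z.-Q.~Chen, Kumagai and Wang \cite{CCKW}, who studied long range random walks in balanced random environments. The jumps whose length is comparable to a given large scale are so numerous that their random rates can be replaced by their means, by moment bounds and the Borel--Cantelli lemma. A structural property, there the balanced condition, takes care of the shorter jumps. This let those authors do without the standard tool of their subject, the Aleksandrov--Bakelman--Pucci estimate, and without stationarity or inverse moments. Self-averaging of long jumps also underlies \cite{BD,CGW}. Here the same averaging replaces the random couplings on the bonds between two adjacent blocks by their means.

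\item[(iii)] The structural property that takes care of all the other bonds is the diamagnetic inequality, for which see Simon \cite{Si}. Twisting the bonds between two blocks cannot lower the free energy. If the two block spins pointed in different directions, a twist chosen after observing them would lower it. Lemma \ref{l:loc} bounds the price of such an observation. It is related to the IMS localization formula and to the second law with feedback of Sagawa and Ueda \cite{SU}. The induction over blocks is in the tradition of Dyson \cite{Dy} and of Newman and Schulman \cite{NS}.
\end{itemize}
\end{remark}

Section \ref{s:det} deals with a fixed environment and bounds the total spin by a scalar recursion (Theorem \ref{t:det}). Section \ref{s:rand} analyzes this recursion in random environments and proves the results above. Section \ref{s:ext} contains two extensions and describes what is not covered.

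\section{Long range order in deterministic environments}\label{s:det}

Throughout this section the couplings $J_{xy}=J_{yx}\ge0$ are fixed, with $J_{xx}=0$ and $\sum_yJ_{xy}<\infty$ for every $x$. Constants denoted by $C$ depend only on $S$.

For $k=qd+r$ with $0\le r<d$, let $\D_k$ be the grid partition of $\Z^d$ into boxes whose first $r$ sides have $2^{q+1}$ sites and whose other sides have $2^q$ sites, one box having its lowest corner at the origin. Its elements are the \emph{blocks of level $k$}, and they have $2^k$ sites. For $k\ge1$, each $Q\in\D_k$ is the union of two blocks $Q',Q''\in\D_{k-1}$. Note that $\Lambda_n\in\D_{nd}$. Put $M_k:=S2^{k-1}$.

\medskip

\noindent{\bf Assumption (B)} {\it There are an integer $k_0\ge1$ and numbers $K_k>0$ with $\sum_{k\ge k_0}K_k^{-1}\le1$. For each $k\ge k_0$ and $Q\in\D_k$ there are numbers $a_{xy}\ge-1$ such that
$$
J_{xy}\ge\tilde J_{xy}:=K_kM_k^{-2}(1+a_{xy}),\qquad x\in Q',\ y\in Q''.
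$$}

In particular $K_k\ge1$. The assumption is useful when the $a_{xy}$ average out, and we measure this by
$$
\e_Q:=4^{1-k}\max_{\xi\in[-1,1]^{Q'},\ \zeta\in[-1,1]^{Q''}}\Big|\sum_{x\in Q',\,y\in Q''}a_{xy}\xi_x\zeta_y\Big|.
$$
For fixed $i,j$, the operators $S^i_x$ with $x\in Q'$ and $S^j_y$ with $y\in Q''$ all commute. Hence
\begin{equation}\label{e:cut}
\Big\|\sum_{x\in Q',\,y\in Q''}a_{xy}S^i_xS^j_y\Big\|\le M_k^2\e_Q .
\end{equation}
We also set
$$
R_Q:=\frac1{|Q|}\sum_{x\in Q,\,y\in\Z^d}J_{xy},\qquad
\partial_Q:=\frac1{|Q|}\sum_{x\in Q,\,y\notin Q}J_{xy},\qquad
e_Q:=2^{k/4}\e_Q+2^{-k/12}(1+R_Q).
$$
Fix a block $\Lambda$ and $\beta>0$, and write $H=H_\Lambda$. Operators below are attached to blocks contained in $\Lambda$.

\subsection{Addition of block spins}

For a block $Q$ let
$$
\mathbf m_Q:=\frac{\bS_Q}{S|Q|},\qquad \sigma_Q:=\frac{T_Q}{S|Q|},\qquad Y_Q:=1-\sigma_Q .
$$
We want to show that $Y_\Lambda$ is small. For $Q\in\D_k$ with $k\ge k_0$, define the self-adjoint operators
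$$
\bar Y_Q:=\tfrac12(Y_{Q'}+Y_{Q''}),\qquad u_Q:=\mathbf m_{Q'}\cdot\mathbf m_{Q''},\qquad v^i_Q:=(\mathbf m_{Q'}\times\mathbf m_{Q''})^i,
$$
and
$$
W_Q:=\sum_{i=1}^3(v^i_Q)^2+(u_Q)_-+M_k^{-2}.
$$
Here $t_\pm:=\max\{\pm t,0\}$. The operator $W_Q$ is small when the spins of the two halves point in the same direction. Finally, put
$$
\Psi(t):=t+\tfrac13(t-\tfrac14)_+ .
$$
This function is increasing, with Lipschitz constant $4/3$.

\begin{lemma}\label{l:geom}
For $k\ge k_0$, $Q\in\D_k$ and $\eta\in(0,1]$,
\begin{align}
Y_Q&\le\bar Y_Q+\eta+\eta^{-3}W_Q,\label{e:g1}\\
Y_Q&\le\Psi(\bar Y_Q)+8000\,W_Q,\label{e:g2}\\
Y_Q&\le K_k^{-1}H_Q+4\e_Q.\label{e:g3}
\end{align}
\end{lemma}

\begin{proof}
We drop the subscripts $Q$ and $k$, and write $\sigma'=\sigma_{Q'}$, $\sigma''=\sigma_{Q''}$ and $\bar\sigma=(\sigma'+\sigma'')/2$. The operators $\sigma,\sigma',\sigma''$ commute, and $\ell:=\bar\sigma-\sigma=Y-\bar Y\ge0$ by the Clebsch--Gordan rule. Expanding $\bS_Q\cdot\bS_Q$ gives
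\begin{equation}\label{e:id1}
4(\bar\sigma^2-\sigma^2)+2\ell/M=2(\sigma'\sigma''-u).
\end{equation}
For $\mathbf a=\bS_{Q'}$ and $\mathbf b=\bS_{Q''}$, the commutation relations give
$|\mathbf a\times\mathbf b|^2=|\mathbf a|^2|\mathbf b|^2-(\mathbf a\cdot\mathbf b)^2-\mathbf a\cdot\mathbf b$. That is,
\begin{equation}\label{e:id2}
|v|^2:=\sum_i(v^i)^2=\sigma'(\sigma'+M^{-1})\,\sigma''(\sigma''+M^{-1})-u^2-M^{-2}u .
\end{equation}
So $u$ and $W$ are functions of $\sigma,\sigma',\sigma''$, and we may treat all these operators as numbers. From \eqref{e:id1} and \eqref{e:id2} we read off
$$
u\le\sigma'\sigma''\le1,\qquad \ell^2\le\ell\bar\sigma\le\tfrac12(\sigma'\sigma''-u),\qquad (\sigma'\sigma'')^2-u^2\le|v|^2+M^{-2}.
$$

If $\sigma'\sigma''\ge\eta^2$, then $\bar\sigma\ge\eta$ and
$$
\sigma'\sigma''-u=(\sigma'\sigma''-|u|)+2u_-\le\eta^{-2}(|v|^2+M^{-2})+2u_-\le2\eta^{-2}W,
$$
so that $\ell\le\eta^{-3}W$. If $\sigma'\sigma''<\eta^2$, then $\ell\le(\eta^2+u_-)^{1/2}\le\eta+\eta^{-3}W$. This proves \eqref{e:g1}.

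Now take $\eta=1/20$. In the second case $\min\{\sigma',\sigma''\}<1/20$, so $\bar Y>19/40$ and $\eta\le\frac13(\bar Y-\frac14)$. This proves \eqref{e:g2}.

By \eqref{e:id1}, $4\sigma^2\ge4\bar\sigma^2-2(\sigma'\sigma''-u)\ge2\sigma'\sigma''+2u\ge4u$. As $\sigma\ge\sigma^2$, we get $Y\le1-u$. On the other hand, $h_{xy}\ge0$ and \eqref{e:cut} give
$$
H_Q\ge\sum_{x\in Q',\,y\in Q''}\tilde J_{xy}h_{xy}\ge K_k(1-u-4\e_Q).
$$
This proves \eqref{e:g3}.
\end{proof}

\subsection{Free energy estimates}

For a density matrix $\rho$ on $\Lambda$, let $\Ent(\rho):=-\Tr\rho\log\rho$, and define its excess free energy by
$$
\FF(\rho):=\Tr\rho H-\beta^{-1}\Ent(\rho)+\beta^{-1}\log\Tr e^{-\beta H}.
$$
By the Gibbs variational principle, $\FF\ge0$, with equality at the Gibbs state. The same principle shows that, for self-adjoint $U$,
\begin{equation}\label{e:var}
\Tr e^{-\beta(H-U)}\le\Tr e^{-\beta H}\quad\Longrightarrow\quad \Tr\rho U\le\FF(\rho)\ \text{ for all }\rho .
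\end{equation}

Let $(U_Q)$ be a family of self-adjoint operators indexed by the blocks $Q\subset\Lambda$ of one level $k$. We say that it \emph{has cost} $\gamma>0$ if
$$
\sum_{Q\in\A}\Tr\rho U_Q\le\gamma\FF(\rho)
$$
for every density matrix $\rho$ and every set $\A$ of such blocks. The following rules are immediate.
\begin{itemize}
\item The property is preserved when the $U_Q$ are decreased or $\gamma$ is increased.
\item The cost of a non-negative linear combination of families is the same combination of their costs.
\item For a block $Q$ of level $l\ge k$, let $\Av_k^QU$ be the average of $U_P$ over the level $k$ blocks $P\subset Q$. If $(U_P)$ has cost $\gamma$, then the level $l$ family $(\Av_k^QU)$ has cost $2^{k-l}\gamma$.
\end{itemize}

\begin{lemma}\label{l:basic}
Let $k\ge k_0$. The following hold at level $k$.
\begin{itemize}
\item[(i)] For each $i$ and each choice of numbers $s_Q\in[-1,1]$, the family $(s_Qv^i_Q-2s_Q^2-6\e_Q)$ has cost $K_k^{-1}$. So does the family $(-u_Q-6\e_Q)$.
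\item[(ii)] The family $(|Q|^{-1}H_Q-C\partial_Q-C/\beta)$ has cost $2^{-k}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $\A$ and angles $\theta_Q$. Put $P^i_{xy}:=\bS_x\cdot\bS_y-S^i_xS^i_y$ and
$$
U:=\sum_{Q\in\A}\ \sum_{x\in Q',\,y\in Q''}\tilde J_{xy}\Big((\cos\theta_Q-1)P^i_{xy}+\sin\theta_Q\,(\bS_x\times\bS_y)^i\Big).
$$
We claim that $\Tr e^{-\beta(H-U)}\le\Tr e^{-\beta H}$. By rotation invariance we may take $i=3$. With $S^\pm_x=S^1_x\pm\mathrm iS^2_x$, we have $S_x^+S_y^-=P^3_{xy}-\mathrm i(\bS_x\times\bS_y)^3$. Thus $-(H-U)$ arises from $-H$ by replacing, on the bonds that occur in $U$, the term $\frac12J_{xy}(S^+_xS^-_y+S^-_xS^+_y)$ with
$$
\tfrac12\big(w_{xy}S^+_xS^-_y+\overline{w_{xy}}\,S^-_xS^+_y\big),\qquad w_{xy}:=(J_{xy}-\tilde J_{xy})+e^{\mathrm i\theta_Q}\tilde J_{xy}.
$$
Here $|w_{xy}|\le J_{xy}$. In the standard basis, $S_x^+S_y^-$ has non-negative entries and zero diagonal. So for a large constant $c$, every entry of $c-(H-U)$ is bounded in modulus by the corresponding entry of $c-H$. The claim follows by expanding the exponential.

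Let $p^i_Q:=u_Q-m^i_{Q'}m^i_{Q''}$, so that $\|p^i_Q\|\le2$. By the claim, \eqref{e:var} and \eqref{e:cut}, the family
$$
\big((\cos\theta_Q-1)p^i_Q+\sin\theta_Q\,v^i_Q-6\e_Q\big)
$$
has cost $K_k^{-1}$. For the first assertion take $\theta_Q=\arcsin s_Q$, for which $1-\cos\theta_Q\le s_Q^2$. For the second take $\theta_Q=\pi$, average over $i$ using $\sum_ip^i_Q=2u_Q$, and multiply by $3/4$.

(ii) Let $D$ be the union of the blocks in $\A$, and let $Z'$ be the partition function of $\Lambda\setminus D$. Since $H-\sum_{\A}H_Q\ge H_{\Lambda\setminus D}$,
$$
\Tr e^{-\beta(H-\sum_{\A}H_Q)}\le(2S+1)^{|D|}Z'.
$$
Also $H\le H_{\Lambda\setminus D}+\sum_{\A}(H_Q+C|Q|\partial_Q)$, and each $H_Q$ has the eigenvalue $0$. Hence
$\Tr e^{-\beta H}\ge Z'\exp(-C\beta\sum_{\A}|Q|\partial_Q)$. Now apply \eqref{e:var}.
\end{proof}

In Lemma \ref{l:basic}(i) the twist has to be fixed in advance. The next lemma allows it to depend on the value of the observable.

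\begin{lemma}\label{l:loc}
Let $k\ge k_0$, and let $(O_Q)$ be one of the level $k$ families $(-u_Q)$, $(v^i_Q)$ and $(\bar Y_Q)$. Let $I\subset[-1,1]$ be finite, let $\pi_s>0$ satisfy $\sum_{s\in I}\pi_s\le1$, and let $c_Q(s)$ be real numbers. Suppose that $(s_QO_Q-c_Q(s_Q))$ has cost $\gamma$ for every choice of $s_Q\in I$. Define
$$
g_Q(t):=\max_{s\in I}\big\{st-c_Q(s)+\gamma\beta^{-1}\log\pi_s\big\}.
$$
Then the family $\big(g_Q(O_Q)-2^{-k/3}(1+C\gamma R_Q)\big)$ has cost $\gamma$.
\end{lemma}

\begin{proof}
(1) We first show that $\|[O_Q,[O_Q,h_{xy}]]\|\le C4^{-k}$ for every bond.

Let $m,m'$ be components of $\mathbf m_{Q'}$ or $\mathbf m_{Q''}$. Then $\|m\|\le1$ and $\|[m,m']\|\le M_k^{-1}$. If $X$ acts on two sites, then $[m,X]$ acts on the same sites and has norm at most $4SM_k^{-1}\|X\|$. Since $u_Q$ and $v_Q^i$ are bilinear in these components, two applications of the Leibniz rule give the bound for them.

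Next, $\bar Y_Q=1-N/(2M_k)$ with $N:=T_{Q'}+T_{Q''}$. By the selection rule for vector operators, $S^i_x$ changes $T_A$ by $0$ or $\pm1$ if $x\in A$, and it commutes with $T_A$ otherwise. Hence
$e^{\mathrm itN}h_{xy}e^{-\mathrm itN}=\sum_{j=-2}^2e^{\mathrm ijt}X_j$, where the Fourier coefficients satisfy $\|X_j\|\le\|h_{xy}\|$. Differentiating twice gives $\|[N,[N,h_{xy}]]\|\le10\|h_{xy}\|$, as required.

Only bonds meeting $Q$ contribute to $[O_Q,H]$. Therefore
\begin{equation}\label{e:dc}
\|[O_Q,[O_Q,H]]\|\le C2^{-k}R_Q .
\end{equation}

(2) Fix $\A$ and $\rho$, and put $w:=2^{-k/3}$. The operators $O_Q$ act on disjoint blocks, so they commute. For $\xi\in\R^{\A}$ define
$$
F_\xi:=\prod_{Q\in\A}(2\pi w^2)^{-1/4}\exp\Big(-\frac{(O_Q-\xi_Q)^2}{4w^2}\Big),\qquad \Phi(X):=\int F_\xi XF_\xi\,d\xi .
$$
In a joint eigenbasis of the $O_Q$, the map $\Phi$ multiplies the matrix entry between eigenvalues $(o_Q)$ and $(o'_Q)$ by $\prod_Q\exp(-(o_Q-o'_Q)^2/(8w^2))$. So $\Phi$ is the composition of the maps
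$$
\Phi_Q(X):=\mathbf E\big[e^{\mathrm iGO_Q}Xe^{-\mathrm iGO_Q}\big],
$$
where $G$ is a centered Gaussian variable with variance $1/(4w^2)$. Each $\Phi_Q$ is a contraction for the operator norm, and $\Tr\Phi(\rho)H=\Tr\rho\,\Phi(H)$. Concavity of the entropy, Taylor's formula in $G$, and \eqref{e:dc} give
\begin{equation}\label{e:Phi}
\Ent(\Phi(\rho))\ge\Ent(\rho),\qquad
\|\Phi(H)-H\|\le\sum_{Q\in\A}\frac{\|[O_Q,[O_Q,H]]\|}{8w^2}\le C2^{-k/3}\sum_{Q\in\A}R_Q .
\end{equation}

(3) Let $s_Q(t)$ be the smallest maximizer in the definition of $g_Q(t)$. For $\mathbf s\in I^{\A}$, define a number $p_{\mathbf s}\ge0$ and a density matrix $\rho_{\mathbf s}$ by
$$
p_{\mathbf s}\rho_{\mathbf s}=\int_{\{\xi:\ s_Q(\xi_Q)=\mathbf s_Q\text{ for all }Q\in\A\}}F_\xi\rho F_\xi\,d\xi .
$$
Then $\Phi(\rho)=\sum p_{\mathbf s}\rho_{\mathbf s}$. We use the standard bound
$\Ent(\sum p_{\mathbf s}\rho_{\mathbf s})\le\sum p_{\mathbf s}\Ent(\rho_{\mathbf s})-\sum p_{\mathbf s}\log p_{\mathbf s}$; see \cite[Theorem 11.10]{NC}. With $\pi_{\mathbf s}:=\prod_Q\pi_{\mathbf s_Q}$, we have $\sum\pi_{\mathbf s}\le1$, so $-\sum p_{\mathbf s}\log p_{\mathbf s}\le-\sum p_{\mathbf s}\log\pi_{\mathbf s}$ by Jensen's inequality. Together with \eqref{e:Phi}, this yields
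$$
\sum_{\mathbf s}p_{\mathbf s}\FF(\rho_{\mathbf s})\le\FF(\rho)+C2^{-k/3}\sum_{Q\in\A}R_Q-\beta^{-1}\sum_{\mathbf s}p_{\mathbf s}\log\pi_{\mathbf s}.
$$
Apply the hypothesis to the state $\rho_{\mathbf s}$ with the choice $\mathbf s$, and average over $\mathbf s$. We get
\begin{equation}\label{e:feedback}
\sum_{Q\in\A}\sum_{\mathbf s}p_{\mathbf s}\Big(\mathbf s_Q\Tr\rho_{\mathbf s}O_Q-c_Q(\mathbf s_Q)+\frac\gamma\beta\log\pi_{\mathbf s_Q}\Big)\le\gamma\FF(\rho)+C\gamma2^{-k/3}\sum_{Q\in\A}R_Q .
\end{equation}

Let $o$ have the spectral distribution of $O_Q$ in the state $\rho$, and let $\xi$ be $o$ plus an independent centered Gaussian variable with variance $w^2$. As $F_\xi$ commutes with $O_Q$, the inner sum in \eqref{e:feedback} equals
$$
\mathbf E\big[g_Q(\xi)-s_Q(\xi)(\xi-o)\big].
$$
Since $g_Q$ is convex and $|s_Q|\le1$, this is at least $\mathbf E[g_Q(o)]-w=\Tr\rho\,g_Q(O_Q)-2^{-k/3}$. The lemma follows.
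\end{proof}

We record the special case $I=\{0,1\}$, $\pi_0=\pi_1=1/2$ and $c_Q(s)=sb_Q$, where the $b_Q$ are real numbers:
\begin{equation}\label{e:pos}
\begin{split}
&\text{if $(O_Q-b_Q)$ has cost $\gamma$, then so does}\\
&\big((O_Q-b_Q)_+-\gamma/\beta-2^{-k/3}(1+C\gamma R_Q)\big).
\end{split}
\end{equation}

\begin{lemma}\label{l:W}
For $k\ge k_0$, the level $k$ family $\big(W_Q-C(\beta K_k)^{-1}-C2^{-k/4}e_Q\big)$ has cost $C/K_k$.
\end{lemma}

\begin{proof}
Put $a:=(\beta K_k)^{-1/2}$. By Lemma \ref{l:basic}(i), we may apply Lemma \ref{l:loc} with
$$
O_Q=v^i_Q,\quad \gamma=K_k^{-1},\quad I=a\Z\cap[-1,1],\quad \pi_s=e^{-1-(s/a)^2},\quad c_Q(s)=2s^2+6\e_Q .
$$
Indeed, $\sum_{j\in\Z}e^{-j^2}<e$. Then $g_Q(t)=\max_{s\in I}(st-3s^2)-a^2-6\e_Q$.

The spectrum of $v^i_Q$ lies in $[-2,2]$. For $t$ in this interval there is $s\in I$ with $|s-t/6|\le a$, and $st-3s^2=t^2/12-3(s-t/6)^2$. So $g_Q(t)\ge t^2/12-4a^2-6\e_Q$. Since $K_k\ge1$, it follows that
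$$
\big(\tfrac1{12}(v^i_Q)^2-4a^2-6\e_Q-C2^{-k/3}(1+R_Q)\big)
$$
has cost $K_k^{-1}$. By Lemma \ref{l:basic}(i) and \eqref{e:pos}, so does
$$
\big((u_Q)_--a^2-6\e_Q-C2^{-k/3}(1+R_Q)\big).
$$
Add these families, and note that $M_k^{-2}\le C2^{-k/3}$ and $\e_Q+2^{-k/3}(1+R_Q)=2^{-k/4}e_Q$.
\end{proof}

\subsection{Induction over scales}

We now come to the main result of this section.

\begin{theorem}\label{t:det}
Assume {\bf(B)}, and let $k_1>k_0$. There are a constant $C_*$, depending only on $S$, and a summable sequence of positive numbers $(t_k)_{k\ge k_1}$, depending only on $S$, $k_0$, $k_1$ and $(K_k)$, with the following property. For $\beta>0$ define
\begin{align}
\delta_Q&:=C_*\Big(2^{k_0}\partial_Q+\sum_{k=k_0}^{k_1}\Av^Q_ke\Big)+\frac{t_{k_1}}\beta,&&Q\in\D_{k_1},\label{e:rec1}\\
\delta_Q&:=\Psi\Big(\frac{\delta_{Q'}+\delta_{Q''}}2\Big)+C_*e_Q+\frac{t_k}\beta,&&Q\in\D_k,\ k>k_1.\label{e:rec2}
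\end{align}
Then every block $\Lambda$ of level at least $k_1$ satisfies
$\langle T_\Lambda\rangle_{\Lambda,\beta}\ge(1-\delta_\Lambda)S|\Lambda|$.
\end{theorem}

\begin{proof}
We show that, at each level $k\ge k_1$, the family $(Y_Q-\delta_Q)$ has a finite cost $\gamma_k$. Taking $\A=\{\Lambda\}$ and the Gibbs state for $\rho$ then gives $\langle Y_\Lambda\rangle_{\Lambda,\beta}\le\delta_\Lambda$, which is the assertion.

(1) Let $Q\in\D_{k_1}$. Iterate \eqref{e:g1}, with $\eta=2^{-k/12}$ at level $k$, and use \eqref{e:g3} at level $k_0$. The Hamiltonians of the level $k_0$ blocks in $Q$ add up to at most $H_Q$. Hence
$$
Y_Q\le2^{k_0}|Q|^{-1}H_Q+4\Av^Q_{k_0}\e+\sum_{k=k_0+1}^{k_1}\big(2^{-k/12}+2^{k/4}\Av^Q_kW\big).
$$
By Lemma \ref{l:basic}(ii), the first term minus $C2^{k_0}(\partial_Q+1/\beta)$ has cost $2^{k_0-k_1}\le1$. By Lemma \ref{l:W}, the family
$$
\big(2^{k/4}\Av^Q_kW-C2^{k/4}/\beta-C\Av^Q_ke\big)
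$$
has cost $C2^{k/4}2^{k-k_1}$. Moreover, $\e_P\le e_P$ and $2^{-k/12}\le e_P$ for $P\in\D_k$. So, if $C_*$ is large enough and $t_{k_1}:=C(2^{k_0}+2^{k_1/4})$, then $(Y_Q-\delta_Q)$ has cost $\gamma_{k_1}:=C2^{k_1/4}$.

(2) Let $C_1$ be $8000$ times the constant of Lemma \ref{l:W}, and put
$$
\gamma_k:=\tfrac23\gamma_{k-1}+C_1/K_k,\qquad k>k_1.
$$
By {\bf(B)}, $\sum_k\gamma_k<\infty$ and $\gamma_k\le\gamma_{k_1}+C_1\le C2^{k/4}$.

Suppose that the claim holds at level $k-1$, and write $\bar\delta_Q:=(\delta_{Q'}+\delta_{Q''})/2$ for $Q\in\D_k$. Then $(\bar Y_Q-\bar\delta_Q)$ has cost $\gamma_{k-1}/2\le\gamma_k$. By \eqref{e:pos} and the bound $\gamma_k\le C2^{k/4}$, the family
$$
\big((\bar Y_Q-\bar\delta_Q)_+-\gamma_k/\beta-Ce_Q\big)
$$
has cost $\gamma_{k-1}/2$. From \eqref{e:g2},
$$
Y_Q\le\Psi(\bar\delta_Q)+\tfrac43(\bar Y_Q-\bar\delta_Q)_++8000\,W_Q .
$$
Using Lemma \ref{l:W} for the last term, we conclude that
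$\big(Y_Q-\Psi(\bar\delta_Q)-Ce_Q-C\gamma_k/\beta\big)$ has cost $\frac23\gamma_{k-1}+C_1/K_k=\gamma_k$. The constant $C$ here depends neither on $k$ nor on $C_*$. So the claim holds at level $k$, provided that $C_*\ge C$ and $t_k:=C\gamma_k$.
\end{proof}

\section{Ferromagnets in random environments}\label{s:rand}

In this section $C$ may depend on $d$, $S$, $\varphi$ and the constants in {\bf(A0)}, but not on $k_0$, $k_1$ or $\beta$. By {\bf(A0)}, $\sum_{z\ne0}\varphi(|z|)<\infty$. Thus $\sum_yJ_{xy}$ is square integrable for every $x$, and in particular almost surely finite.

\begin{proof}[Proof of Theorem {\rm\ref{t:main}}]
We may assume that $\e\le1/4$.

(1) \emph{Verification of} {\bf(B)}. Blocks of level $k$ have diameter at most $\ell_k:=\sqrt d\,2^{\lceil k/d\rceil}$. Put
$$
K_k:=\kappa_0M_k^2\varphi(\ell_k),\qquad
a_{xy}:=\begin{cases}\kappa(x,y)/\Ee[\kappa(x,y)]-1,&|x-y|\ge r_0,\\-1,&|x-y|<r_0.\end{cases}
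$$
Then $0\le\tilde J_{xy}\le J_{xy}$. As $\varphi$ is non-increasing,
$$
\frac1{K_k}\le C\int_{\ell_k}^{2\ell_k}\frac{dr}{r^{2d+1}\varphi(r)} .
$$
Each of these intervals occurs for at most $d$ values of $k$, and distinct intervals do not overlap. By {\bf(A1)}, Assumption {\bf(B)} holds for every large $k_0$.

(2) \emph{Averaging the bonds between two halves.} Let $Q\in\D_k$ and $N=2^{k-1}$. At most $CN$ pairs in $Q'\times Q''$ have $|x-y|<r_0$. For the other pairs, the $a_{xy}$ are independent and centered, with bounded second moments. The maximum defining $\e_Q$ is attained at one of the $4^N$ pairs of sign vectors. Symmetrize with independent signs, and apply the maximal inequality for sub-Gaussian variables \cite[Section 2.5]{BLM} conditionally on $(a_{xy})$. This gives
$$
N^2\,\Ee[\e_Q]\le CN+2\,\Ee\Big[\Big(2\log(4^N)\sum_{x,y}a_{xy}^2\Big)^{1/2}\Big]\le CN^{3/2}.
$$
Since $\Ee[R_Q]\le C$, we obtain
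\begin{equation}\label{e:mean}
\Ee[e_Q]\le C2^{-k/12}.
\end{equation}
Also $\Ee[\partial_Q]\le C\sum_{z\ne0}\varphi(|z|)\,|Q\setminus(Q-z)|/|Q|$. By dominated convergence,
$b_k:=\sup_{Q\in\D_k}\Ee[\partial_Q]$ tends to $0$ as $k\to\infty$.

(3) \emph{Variance of $\delta_Q$.} For a function $f$ of the environment, let $L_{xy}(f)$ be its Lipschitz constant in the variable $\kappa(x,y)$, and let $L(f)^2$ be the sum of $L_{xy}(f)^2$ over all bonds. For square integrable $f$, the Efron--Stein inequality \cite[Theorem 3.1]{BLM} gives $\Var f\le CL(f)^2$.

For $P\in\D_k$, we have $L_{xy}(\e_P)\le C4^{-k}$ if the bond joins $P'$ to $P''$, and $L_{xy}(\e_P)=0$ otherwise. The constants $L_{xy}(R_P)$ and $L_{xy}(\partial_P)$ are at most $2^{1-k}\varphi(|x-y|)$, and they vanish unless the bond meets $P$. Hence
$$
L(e_P)^2+L(\partial_P)^2\le C2^{-k}.
$$
Let $Q\in\D_n$ with $n\ge k_1$. Since $\Psi$ has Lipschitz constant $4/3$, \eqref{e:rec1} and \eqref{e:rec2} give
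$$
L_{xy}(\delta_Q)\le C2^{k_0}\sum_{k=k_0}^n\Big(\frac23\Big)^{n-k}\sum_{P\in\D_k,\,P\subset Q}\big(L_{xy}(e_P)+L_{xy}(\partial_P)\big).
$$
A bond meets at most two blocks of each level. By Minkowski's inequality, with $q:=2\sqrt2/3<1$,
\begin{equation}\label{e:varQ}
(\Var\delta_Q)^{1/2}\le C2^{k_0}\sum_{k=k_0}^n\Big(\frac23\Big)^{n-k}\big(2^{n-k}2^{-k}\big)^{1/2}\le C2^{k_0}q^n .
\end{equation}

(4) \emph{Mean of $\delta_Q$.} Put $D_n:=\sup_{Q\in\D_n}\Ee[\delta_Q]$. By \eqref{e:rec1} and \eqref{e:mean},
$$
D_{k_1}\le C\big(2^{k_0}b_{k_1}+2^{-k_0/12}\big)+t_{k_1}/\beta .
$$
Suppose that $n>k_1$ and $D_{n-1}\le1/4$. Then $(\bar\delta_Q-\frac14)_+\le|\bar\delta_Q-\Ee\bar\delta_Q|$ for $Q\in\D_n$. So \eqref{e:rec2}, \eqref{e:mean} and \eqref{e:varQ} yield
$$
D_n\le D_{n-1}+C2^{k_0}q^n+C2^{-n/12}+t_n/\beta .
$$
The bound on $D_{k_1}$ and all these increments add up to at most
$$
C2^{-k_0/12}+C2^{k_0}\big(b_{k_1}+q^{k_1}\big)+\beta^{-1}\sum_{k\ge k_1}t_k .
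$$
Choose first $k_0$, then $k_1$, and then $\beta=\beta_0$, so that each of the three terms is at most $\e/3$. These choices are non-random. By induction, $D_n\le\e$ for all $n\ge k_1$.

By \eqref{e:varQ}, Chebyshev's inequality and the Borel--Cantelli lemma, almost surely $\limsup_n\delta_{\Lambda_n}\le\e$ at $\beta=\beta_0$. Since $\delta_Q$ decreases in $\beta$, the same holds on this event for all $\beta\ge\beta_0$. Theorem \ref{t:det} now gives \eqref{e:main}.

(5) The first part of \eqref{e:main2} follows from
$\sum_{x,y\in\Lambda}\langle\bS_x\cdot\bS_y\rangle=\langle T_\Lambda(T_\Lambda+1)\rangle\ge\langle T_\Lambda\rangle^2$.

For the second part, let $Z(\lambda)$ be the partition function in the field $\lambda>0$. The Hamiltonian $H_\Lambda$ commutes with $\bS_\Lambda$. So in zero field, given $T_\Lambda$, the value of $S^3_\Lambda$ is uniform on $\{-T_\Lambda,\dots,T_\Lambda\}$. Convexity of $\log Z$ and Jensen's inequality give
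$$
\beta\lambda\langle S^3_\Lambda\rangle_{\Lambda,\beta,\lambda}\ge\log\frac{Z(\lambda)}{Z(0)}
\ge\log\frac{\langle e^{\beta\lambda T_\Lambda}\rangle_{\Lambda,\beta}}{2S|\Lambda|+1}
\ge\beta\lambda\langle T_\Lambda\rangle_{\Lambda,\beta}-\log(2S|\Lambda|+1).
$$
Take $\Lambda=\Lambda_n$, divide by $\beta\lambda|\Lambda_n|$, and use \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{p:MW}}]
Let $f$ be a real, finitely supported function on $\Z^d$ with $f(0)=1$, and put $f_z:=f(\cdot-z)$. Write
$\mathcal E_J(f):=\sum_{\{x,y\}}J_{xy}(f(x)-f(y))^2$, and let $\mathcal E_\varphi$ be the same form with $\kappa\equiv1$.

Bogoliubov's inequality, as used in \cite{MW}, states that
$|\langle[B,X]\rangle|^2\le\beta\langle X^2\rangle\langle[B,[\tilde H,B]]\rangle$
for self-adjoint $B$ and $X$, in the Gibbs state of a Hamiltonian $\tilde H$. Apply it with
$$
\tilde H=H_\Lambda-\lambda S^3_\Lambda,\qquad X=S^2_z,\qquad B=\sum_{x\in\Lambda}f_z(x)S^1_x .
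$$
Since $h_{xy}$ commutes with $S^1_x+S^1_y$, we get
$\langle S^3_z\rangle_{\Lambda,\beta,\lambda}^2\le C\beta(\mathcal E_J(f_z)+\lambda\|f\|_2^2)$ for $z\in\Lambda$.

The average $|\Lambda_n|^{-1}\sum_{z\in\Lambda_n}\mathcal E_J(f_z)$ is linear in $\kappa$. Its coefficients are non-negative, add up to $\mathcal E_\varphi(f)$, and are at most $4\varphi(1)\|f\|_2^2/|\Lambda_n|$. So its mean is at most $C\mathcal E_\varphi(f)$, and its variance is $O(|\Lambda_n|^{-1})$. By the Borel--Cantelli lemma, almost surely $m^*(\beta)^2\le C\beta\mathcal E_\varphi(f)$ for all $\beta$. Recurrence is equivalent to the existence of a sequence of such functions $f$ with $\mathcal E_\varphi(f)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{c:sharp}}]
In both parts the stated condition is equivalent to {\bf(A1)}, so it is sufficient by Theorem \ref{t:main}. For necessity, by Proposition \ref{p:MW} it is enough to check recurrence when the condition fails. By the Chung--Fuchs criterion, the walk is recurrent if $1/\psi$ is not integrable near $0$, where $\psi(\theta):=\sum_{z\ne0}\varphi(|z|)(1-\cos\theta\cdot z)$.

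If $\varphi(r)\le Cr^{-2d}$, then for small $\theta$ we have $\psi(\theta)\le C|\theta|$ when $d=1$, and $\psi(\theta)\le C|\theta|^2\log(1/|\theta|)$ when $d=2$. This settles (i), and also (ii) when the index of regular variation is less than $-2$.

If the index is larger than $-2$, the series in (ii) converges. If it equals $-2$, Karamata's theorem gives $\psi(\theta)\le C|\theta|^{-1}\varphi(1/|\theta|)$, so that
$\int_0^1d\theta/\psi(\theta)\ge c\int_1^\infty dr/(r^3\varphi(r))$. The last integral is infinite when the series diverges.
\end{proof}

\section{Extensions and remarks}\label{s:ext}

\subsection{Extensions}

For deterministic couplings, the upper and lower bounds need not match. Suppose that $\varphi$ is positive and non-increasing and satisfies {\bf(A1)}, and that
$$
\varphi(|x-y|)\mathbf 1_{\{|x-y|\ge r_0\}}\le J_{xy}\le\bar J(x-y)\qquad\text{with}\quad\sum_z\bar J(z)<\infty .
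$$
Then the conclusion of Theorem \ref{t:main} holds. Indeed, take $K_k=M_k^2\varphi(\ell_k)$ and $a_{xy}=-\mathbf 1_{\{|x-y|<r_0\}}$. Then $\e_Q\le C2^{-k}$, $R_Q\le C$ and $\sup_{Q\in\D_k}\partial_Q\to0$. Steps (4) and (5) of the proof apply, with all variances equal to zero. In particular, in every dimension, the nearest neighbor ferromagnet orders at low temperature once an arbitrarily weak tail $c|x-y|^{-(d+\alpha)}$ with $c>0$ and $0<\alpha<d$ is added.

For $S=1/2$, Theorem \ref{t:main} is also a statement about interacting long range random walks. Let the contents of the sites $x,y\in\Lambda$ be exchanged at rate $J_{xy}/2$ during the time interval $[0,\beta]$. Weight the law of the resulting permutation by $2^{\#\text{cycles}}$, and call the normalized law $\mathbf P_{\Lambda,\beta}$. T\'oth's representation \cite{T2} states that
$$
\langle\bS_x\cdot\bS_y\rangle_{\Lambda,\beta}=\tfrac34\,\mathbf P_{\Lambda,\beta}(x\text{ and }y\text{ lie in the same cycle}).
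$$
By \eqref{e:main2}, in almost every environment and for $\beta\ge\beta_0$, two independent uniform points of $\Lambda_n$ lie in the same cycle with probability at least $(1-\e)^2/3-o(1)$. So the weighted interchange process has macroscopic cycles.

\subsection{Remarks}

In view of Proposition \ref{p:MW}, one may expect order at low temperature whenever the walk with rates $\varphi(|x-y|)$ is transient. We have proved this for power laws in dimensions one and two, for regularly varying $\varphi$ in dimension one, and for $0<\alpha<d$ in dimensions $d\ge3$.

The proof needs the direct coupling $K_k$ between adjacent blocks to satisfy $\sum_kK_k^{-1}<\infty$. It therefore says nothing about finite range interactions, about $\alpha\ge d\ge3$, or about $d=2$ with $\varphi(r)\sim r^{-4}(\log r)^\gamma$ and $0<\gamma\le1$. In those cases the stiffness at a given scale comes mainly from much shorter bonds, and averaging the bonds of comparable length does not capture it.

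\begin{thebibliography}{99}

\bibitem{Ba} T. Ba{\l}aban, A low temperature expansion for classical $N$-vector models. I. A renormalization group flow, \emph{Comm. Math. Phys.} {\bf167} (1995).

\bibitem{BPK} C. A. Bonato, J. F. Perez and A. Klein, The Mermin--Wagner phenomenon and cluster properties of one- and two-dimensional systems, \emph{J. Stat. Phys.} {\bf29} (1982).

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BD} A. Bou-Rabee and P. Dario, Quantitative homogenization for the critical long-range random conductance model, arXiv:2604.21143.

\bibitem{Br} P. Bruno, Absence of spontaneous magnetic order at nonzero temperature in one- and two-dimensional Heisenberg and XY systems with long-range interactions, \emph{Phys. Rev. Lett.} {\bf87} (2001).

\bibitem{CCKW} X. Chen, Z.-Q. Chen, T. Kumagai and J. Wang, Quenched invariance principle for long range random walks in balanced random environments, arXiv:2007.03391.

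\bibitem{CGW} X. Chen, C. Gu and J. Wang, Quantitative stochastic homogenization for long-range random walks with critical jump index, arXiv:2604.21162.

\bibitem{CGS} M. Correggi, A. Giuliani and R. Seiringer, Validity of the spin-wave approximation for the free energy of the Heisenberg ferromagnet, \emph{Comm. Math. Phys.} {\bf339} (2015).

\bibitem{Dy} F. J. Dyson, Existence of a phase-transition in a one-dimensional Ising ferromagnet, \emph{Comm. Math. Phys.} {\bf12} (1969).

\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, \emph{J. Stat. Phys.} {\bf18} (1978).

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity. I. General theory and long range lattice models, \emph{Comm. Math. Phys.} {\bf62} (1978).

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} {\bf50} (1976).

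\bibitem{GS} C. Garban and T. Spencer, Continuous symmetry breaking along the Nishimori line, \emph{J. Math. Phys.} {\bf63} (2022).

\bibitem{HS} C. A. Hurst and S. Sherman, Griffiths' theorems for the ferromagnetic Heisenberg model, \emph{Phys. Rev. Lett.} {\bf22} (1969).

\bibitem{KP} H. Kunz and C.-E. Pfister, First order phase transition in the plane rotator ferromagnetic model in two dimensions, \emph{Comm. Math. Phys.} {\bf46} (1976).

\bibitem{Li} E. H. Lieb, Long range order for the quantum Heisenberg model, IAMP list of open problems in mathematical physics, 1999.

\bibitem{MW} N. D. Mermin and H. Wagner, Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models, \emph{Phys. Rev. Lett.} {\bf17} (1966).

\bibitem{NS} C. M. Newman and L. S. Schulman, One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$, \emph{Comm. Math. Phys.} {\bf104} (1986).

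\bibitem{NC} M. A. Nielsen and I. L. Chuang, \emph{Quantum Computation and Quantum Information}, Cambridge University Press, 2000.

\bibitem{Pe} O. Penrose, Bose--Einstein condensation in an exactly soluble system of interacting particles, \emph{J. Stat. Phys.} {\bf63} (1991).

\bibitem{SU} T. Sagawa and M. Ueda, Second law of thermodynamics with discrete quantum feedback control, \emph{Phys. Rev. Lett.} {\bf100} (2008).

\bibitem{Si} B. Simon, Universal diamagnetism of spinless Bose systems, \emph{Phys. Rev. Lett.} {\bf36} (1976).

\bibitem{Sp} E. R. Speer, Failure of reflection positivity in the quantum Heisenberg ferromagnet, \emph{Lett. Math. Phys.} {\bf10} (1985).

\bibitem{T1} B. T\'oth, Phase transition in an interacting Bose system. An application of the theory of Ventsel' and Freidlin, \emph{J. Stat. Phys.} {\bf61} (1990).

\bibitem{T2} B. T\'oth, Improved lower bound on the thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet, \emph{Lett. Math. Phys.} {\bf28} (1993).

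\end{thebibliography}

\end{document}
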